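\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\T{{\mathcal T}}
\def\N{{\mathcal N}}
\def\O{{\mathcal O}}
\def\F{{\mathcal F}}
\def\1{{\mathbf 1}}
\def\w{{\tt w}}
\def\eps{\varepsilon}
\def\om{\omega}
\DeclareMathOperator{\adj}{adj}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Inverse Strichartz estimates for indefinite symbols]{Inverse
Strichartz estimates for Schr\"odinger equations with indefinite
quadratic symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inverse Strichartz theorem for the non-elliptic
Schr\"odinger equation, in any dimension and for any signature. We
deduce that the Strichartz inequalities have extremizers, and that
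hyperbolic paraboloids satisfy scale invariant restriction estimates
beyond the Stein--Tomas exponent. The argument extends to quadratic
surfaces of higher codimension whose dispersive rate is in weak $L^1$.
It has two ingredients: the weak type of the rate, which allows us to
discard refocusing times, and the explicit kernel of the propagator,
which reduces the problem to counting rectangles. No bilinear
restriction estimate is used.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

We study the Schr\"odinger equation on $\R^n$,
\begin{equation}\label{eq:schr}
i\partial_t u+\frac12\operatorname{div}(Q\nabla u)=0\quad;\quad
u\big|_{t=0}=f\in L^2(\R^n)\,,
\end{equation}
where the real symmetric matrix $Q$ is invertible, but not necessarily
definite. More generally, we allow $k\ge1$ time variables. Let
$Q=(Q_1,\dots,Q_k)$ be real symmetric $n\times n$ matrices. For
$t\in\R^k$, set $Q(t)=\sum t_jQ_j$ and
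\begin{equation*}
U(t)f(x)=(2\pi)^{-n/2}\int_{\R^n}
e^{ix\cdot\xi-\frac i2\xi\cdot Q(t)\xi}\,\widehat f(\xi)\,d\xi\,.
\end{equation*}
Then $U$ is a unitary group. The map $\widehat f\mapsto Uf$ is the
Fourier extension operator of a quadratic surface of dimension $n$ and
codimension $k$, which is a hyperbolic paraboloid if $k=1$ and $Q$ is
indefinite. The explicit kernel of $U(t)$ yields
\begin{equation}\label{eq:disp}
\|U(t)\|_{L^1\to L^\infty}\le\w(t)^\gamma\,,\quad\text{where }
\w=D^{-k/n},\quad D(t)=|\det Q(t)|,\quad\gamma=\frac n{2k}\,.
\end{equation}
Our standing assumption is that the dispersive rate is in weak $L^1$:
\begin{equation}\label{eq:H}
\w\in L^1_w(\R^k)\,.
\end{equation}
If $k=1$, this says that $Q$ is invertible. If $k\ge2$, then $\w$ may
be infinite on a whole cone of times, at which the solution can refocus
in some directions. We call $(q,r)$ \emph{admissible} if $2<q,r<\infty$
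and $\frac1q+\frac\gamma r=\frac\gamma2$. For such pairs,
\eqref{eq:H} implies
\begin{equation}\label{eq:stri}
\|Uf\|_{L^q(\R^k;L^r(\R^n))}\le C\|f\|_{L^2}\,.
\end{equation}
The diagonal case $q=r=p:=2+\frac{4k}n$ is the Stein--Tomas inequality.

We address three questions. Which data nearly saturate
\eqref{eq:stri}? Is the best constant attained? Does the Stein--Tomas
inequality extend, in scale invariant form, to $\widehat f\in L^a$ with
$a>2$?

In the elliptic case ($k=1$, $Q>0$), the answers are classical. Near
saturation forces concentration on a wave packet: see
\cite{Bo98,MV,MVV} for $n=2$, \cite{CK} for $n=1$, and \cite{BV} for
$n\ge3$. This inverse theorem underlies the large data theory of the
mass critical nonlinear equation. Extremizers exist
\cite{Kunze,Foschi,Shao}, and the third question was answered in
\cite{TVV}. For $n\ge3$, these proofs rely on bilinear restriction
estimates, such as that of \cite{Tao}.

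When $Q$ is indefinite, the bilinear estimates \cite{Lee,Vargas} require
more than the separation of the frequency supports, because the surface
contains lines. For $n=2$ there are only two null directions, and one
can decompose along each of them. This led to the refined estimate of
Rogers and Vargas \cite{RV}, to the profile decomposition and the
extremizers of Dodson, Marzuola, Pausader and Spirn \cite{DMPS}, and to
the scale invariant estimates of Stovall \cite{Stovall}. For $n\ge3$,
the null directions form a continuum, and to our knowledge the three
questions have remained open. It is known that Gaussians are not
extremizers \cite{COS}. The estimates beyond the Stein--Tomas exponent
in \cite{Barron,HI} concern compact pieces of the surface and lie off
the scaling line. For restriction estimates in higher codimension, see
\cite{GGO} and the references therein.

Assumption \eqref{eq:H} reflects an observation of Carles \cite{Carles}, made for
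quadratic potentials with both repulsive and confining directions: the
$TT^*$ argument of \cite{KT} only sees the distribution function of the
dispersive rate. Refocusing is therefore harmless as long as this rate
is in weak $L^1$. (For quadratic surfaces, the equivalent integrability
condition on the sphere goes back to \cite{Christ,Mock}.) We use this
condition in the inverse problem, when splitting $TT^*$ according to the size
of $\w$.

For a parallelepiped $\tau=\xi_0+G[0,1]^n$, $G\in GL_n(\R)$, define
$f_\tau$ by $\widehat{f_\tau}=\1_\tau\widehat f$, and set
\begin{equation*}
\kappa(\tau)=|\det G|^{-2/n}\max_j\|G^TQ_jG\|\,.
\end{equation*}
This number measures the eccentricity of $\tau$ relative to $Q$. If
$k=1$ and $\kappa(\tau)$ is bounded, then up to a bounded distortion,
$\tau$ is the image of a cube under the group $O(Q)$, which is not
compact in the indefinite case. Everything will follow from a statement
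about a single level set.

\begin{prop}\label{prop:main}
Assume \eqref{eq:H}. There exists $C_0=C_0(Q)\ge 1$ with the following
property. If $0<\eps\le\frac12$, $\|f\|_{L^2}=1$ and
\begin{equation*}
\big|\{(t,x)\ ;\ |U(t)f(x)|>1\}\big|\ge\eps\,,
\end{equation*}
then there is a parallelepiped $\tau$ such that
\begin{equation*}
|\tau|=1\quad;\quad\kappa(\tau)\le\eps^{-C_0}\quad;\quad
\|Uf_\tau\|_{L^\infty(\R^{k+n})}\ge\eps^{C_0}\,.
\end{equation*}
\end{prop}

By \emph{symmetries}, we mean space-time translations, Galilean
transforms, $L^2$ preserving dilations, and the linear changes of
variables which preserve $Q$ (see Section~\ref{sec:strichartz}). For the
model case \eqref{eq:schr}, we obtain:

\begin{theo}\label{theo:hyp}
Let $n\ge1$, $k=1$, and let $Q$ be invertible, of any signature.\\
$1.$ There exist $\theta\in\,]0,1[$ and $C$ such that for all
$f\in L^2(\R^n)$,
\begin{equation}\label{eq:refined}
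\|Uf\|_{L^p}\le C\|f\|_{L^2}^{1-\theta}
\left(\sup_\tau\frac{\|Uf_\tau\|_{L^\infty}}
{\kappa(\tau)\,|\tau|^{1/2}}\right)^\theta .
\end{equation}
$2.$ There exists $a_0>2$ such that for $1\le a<a_0$,
\begin{equation}\label{eq:restriction}
\|Uf\|_{L^b}\le C_a\|\widehat f\,\|_{L^a(\R^n)}\,,\quad
\text{where }b=\frac p2\,a'\,.
\end{equation}
$3.$ For every admissible pair, the best constant in \eqref{eq:stri} is
attained. Moreover, every normalized maximizing sequence has a
subsequence which converges in $L^2$ after applying symmetries.
\end{theo}

Here is the idea of the proof. If the level set is large, then $TT^*$
provides a time slice $A$, of bounded measure, which carries a function
whose evolution is large in $L^4$. By the explicit kernel, $A$ contains
many parallelograms whose sides are almost orthogonal for $Q^{-1}$.
Orthogonality to $n$ independent vectors confines a side to a
parallelepiped, so a substantial part of $A$ lies in a convex set of
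bounded volume. On a convex set, a polynomial which is often small is
small everywhere, and this bounds the eccentricity. The signature plays
no role.

The passage from a time slice to an $L^4$ count is borrowed from the
finite field argument of Mockenhaupt and Tao \cite{MT}, which has its
origin in \cite{Carbery} and was applied to isotropic forms in
\cite{Lewko}. A reduction to a single time scale also appears in
\cite{JKV}.

To state the general result, write $Q^G=(G^TQ_jG)_{1\le j\le k}$, and
$\O=\{Q^G\ ;\ |\det G|=1\}$.

\begin{theo}\label{theo:gene}
Let $n,k\ge1$, and assume \eqref{eq:H}. Then points $1$ and $2$ of
Theorem~\ref{theo:hyp} hold. If $\O$ is closed, so does point $3$. In
general, for every admissible pair, there exists $Q'\in\overline\O$ for
which \eqref{eq:stri} has the same best constant as for $Q$, and has an
extremizer.
\end{theo}

\begin{rema}
If $k<n$, then \eqref{eq:H} holds for almost every $Q$. This and other
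examples are checked in Remark~\ref{rem:examples}.
\end{rema}

Section~\ref{sec:strichartz} collects the linear estimates.
Proposition~\ref{prop:main} is proved in Section~\ref{sec:prop}, and the
two theorems in Section~\ref{sec:theo}. Section~\ref{sec:discussion}
describes what is left open.

\section{Strichartz estimates}
\label{sec:strichartz}

We denote by $\F$ the unitary Fourier transform. If $D(t)\ne0$, then
\begin{equation}\label{eq:kernel}
|U(t)g(x)|=D(t)^{-1/2}\left|\F\left(e^{\frac i2y\cdot Q(t)^{-1}y}g\right)
\left(Q(t)^{-1}x\right)\right| ,
\end{equation}
which gives \eqref{eq:disp}. Interpolating with the conservation of the
$L^2$ norm, we find for any admissible pair
\begin{equation}\label{eq:dispr}
\|U(t)\|_{L^{r'}\to L^r}\le\w(t)^{2/q}\,.
\end{equation}
Since $\w^{2/q}\in L^{q/2}_w(\R^k)$ and $q>2$, convolution with this
function maps $L^{q'}(\R^k)$ to $L^q(\R^k)$, by the weak Young inequality
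\cite[Sect.~4.3]{LL}. The $TT^*$ argument then yields \eqref{eq:stri},
as in \cite[Sect.~2]{Carles}. The constant depends on $Q$ only through
$\|\w\|_{L^1_w}$.

Because $\w$ is homogeneous of degree $-k$, polar coordinates give
\begin{equation}\label{eq:weak}
|\{\w>\alpha\}|=\frac1{k\alpha}\int_{S^{k-1}}\w(\om)\,d\om\,.
\end{equation}
So \eqref{eq:H} means that $\w\in L^1(S^{k-1})$. We need to know that
the refocusing region is thin at infinity.

\begin{lem}\label{lem:tail}
Under \eqref{eq:H}, there exist $\eta,C>0$ such that for all
$\alpha,R>0$,
\begin{equation*}
\big|\{t\ ;\ |t|>R,\ \w(t)>\alpha\}\big|\le C\alpha^{-1-\eta}R^{-k\eta}\,.
\end{equation*}
\end{lem}
\begin{proof}
We have $\w\in L^{1+\eta}(S^{k-1})$ for some $\eta>0$. This is trivial
if $k=1$. If $k\ge2$, resolution of singularities (see \cite{Atiyah})
reduces the integral of $D^{-s}$ on the sphere to finitely many integrals
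of monomials $\prod|z_i|^{m_i-sn_i}$ near the origin, and their
convergence is an open condition on $s$. Therefore
$\int_{|t|>R}\w^{1+\eta}=CR^{-k\eta}$, and we conclude by Chebyshev's
inequality.
\end{proof}

The mixed norm in \eqref{eq:stri} is invariant under $f\mapsto U(t_0)f$,
under translations of $f$, under the dilations
$f\mapsto\mu^{n/2}f(\mu\,\cdot)$, and under Galilean transforms, since
\begin{equation*}
\big|U(t)\big(e^{-i\xi_0\cdot y}f\big)(x)\big|
=\big|U(t)f\big(x+Q(t)\xi_0\big)\big|\,.
\end{equation*}
For $|\det G|=1$, define $f^G$ by
$\widehat{f^G}(\xi)=\widehat f(G\xi)$. Indicating the dependence on $Q$,
we have
\begin{equation}\label{eq:change}
U_{Q^G}(t)f^G(x)=U_Q(t)f\big(G^{-T}x\big)\,.
\end{equation}
All the elements of $\overline\O$ have the same function $D$, hence the
same rate $\w$. We fix once and for all a basis $\om_1,\dots,\om_k$ of
$\R^k$, made of unit vectors with $D(\om_j)\neq0$, and we write
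$\|Q\|=\max_j\|Q_j\|$. The next lemma is a crude local smoothing
estimate, whose constant is controlled along $\overline\O$.

\begin{lem}\label{lem:smoothing}
Let $Q'\in\overline\O$ with $\|Q'\|\le L$, and let $L,R,M\ge1$. If
$\widehat f$ is supported in $\{|\xi|\ge M\}$, then
\begin{equation*}
\int_{|t|\le R}\int_{|x|\le R}|U_{Q'}(t)f(x)|^2\,dx\,dt
\le C R^{n+k}L^nM^{-1}\|f\|_{L^2}^2\,,
\end{equation*}
where $C$ depends only on $Q$.
\end{lem}
\begin{proof}
By translation invariance, it suffices to estimate the integral on the
unit ball of $\R^{k+n}$. We may assume that $M/L^n$ is large. Let
$B=Q'(\om_1)$ and $\varphi(\xi)=\frac12\xi\cdot B\xi$. Then
$\|B\|\le CL$, and $\|B^{-1}\|\le CL^{n-1}$ by Cramer's rule. Majorize
the indicator function of the unit ball by a nonnegative Schwartz
function whose Fourier transform is supported in the unit ball. The
integral is then at most
\begin{equation*}
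C\iint|\widehat f(\xi)|\,|\widehat f(\zeta)|\,
\1_{|\xi-\zeta|\le1}\,\1_{|\varphi(\xi)-\varphi(\zeta)|\le1}
\,d\xi\,d\zeta\,.
\end{equation*}
Fix $|\xi|\ge M$. On the unit ball centered at $\xi$, the derivative of
$\varphi$ in the direction of $B\xi$ is at least
$|B\xi|-\|B\|\ge cML^{1-n}$. Hence the relevant $\zeta$ form a set of
measure at most $CL^{n-1}/M$. Schur's test gives the result.
\end{proof}

\begin{rema}\label{rem:examples}
(i) If $k=1$, then $\O$ consists of the symmetric matrices with the same
determinant and signature as $Q$, so it is closed. For any $k$, the
orbit is closed if one of its elements $Q'$ is such that
$\sum(Q'_j)^2$ is a scalar matrix. Indeed, $Q'$ is then a critical point
of the Hilbert--Schmidt norm on the orbit, and the real Kempf--Ness
theorem \cite{RS} applies.

(ii) Let $k<n$. If the $Q_j$ are independent GOE matrices, so that
$Q(\om)$ is a GOE matrix for $|\om|=1$, the joint density of the
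eigenvalues shows that ${\mathbb E}\,D(\om)^{-k/n}<\infty$. By Fubini's
theorem, \eqref{eq:H} holds for almost every $Q$.

(iii) Let $k<n$ and $Q(t)=\operatorname{diag}(v_1\cdot t,\dots,v_n\cdot t)$,
where any $k$ of the vectors $v_i$ are independent. The zeros of $D$ on
the sphere are simple normal crossings, so \eqref{eq:H} holds, although
for $k\ge2$ the rate is infinite on $n$ hyperplanes. Rescaling the
coordinates makes all the $|v_i|$ equal, so $\O$ is closed by (i).
\end{rema}

\section{Proof of Proposition~\ref{prop:main}}
\label{sec:prop}

We begin with two lemmas. For $R\ge2$, let
\begin{equation*}
\T_R=\{t\in\R^k\ ;\ |t|\le R,\ D(t)\ge1/R\}\,.
\end{equation*}
For $A\subset\R^n$, let ${\mathcal S}(A)$ be the set of
$(\om,y,h,l)\in S^{k-1}\times\R^{3n}$ such that $D(\om)\ne0$ and
\begin{equation*}
y,\ y+h,\ y+l\in A\quad;\quad|h\cdot Q(\om)^{-1}l|\le1\,.
\end{equation*}

\begin{lem}\label{lem:L4}
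If $|A|\le1$ and $|g|\le\1_A$, then
\begin{equation*}
\int_{\T_R}\|U(t)g\|_{L^4}^4\,dt\le CR^{k+3}\,|{\mathcal S}(A)|\,,
\end{equation*}
where $C$ depends on $Q$ only through the function $D$.
\end{lem}
\begin{proof}
Write $t=\om/s$, with $|\om|=1$ and $s>0$. On $\T_R$, we have
$1/R\le s\le C_1R$, and $dt=s^{-k-1}ds\,d\om$. By \eqref{eq:kernel} and
Plancherel's formula,
$\|U(t)g\|_{L^4}^4=(2\pi)^{-n}D(t)^{-1}I(\om,s)$, where
\begin{equation*}
I(\om,s)=\iiint g(y)\,\overline g(y+h)\,\overline g(y+l)\,g(y+h+l)\,
e^{is\,h\cdot Q(\om)^{-1}l}\,dy\,dh\,dl\,.
\end{equation*}
This integral converges absolutely. It is nonnegative for every
$s\in\R$, being a multiple of the fourth power of an $L^4$ norm. We may
assume $C_1\ge1$. Let $\chi\ge0$ be a Schwartz function with $\chi\ge1$
on $[-1,1]$ and $\widehat\chi$ supported in $[-1,1]$. The quantity to be
estimated is at most
\begin{equation*}
R^{k+2}\int_{S^{k-1}}\int_\R\chi\Big(\frac s{C_1R}\Big)I(\om,s)\,ds\,d\om\,.
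\end{equation*}
Integrate first in $s$. This produces a factor which is $O(R)$, and
which vanishes unless $|h\cdot Q(\om)^{-1}l|\le1$.
\end{proof}

\begin{lem}\label{lem:geom}
Let $|A|\le1$, let $B$ be an invertible matrix, and suppose that
\begin{equation*}
\big|\{(h,l)\in A\times A\ ;\ |h\cdot Bl|\le1\}\big|\ge\delta>0\,.
\end{equation*}
Then there is a parallelepiped $K$ such that
\begin{equation*}
|K|\le\frac C{\delta\,|\det B|}\quad;\quad|A\cap K|\ge c\,\delta^{n+1}\,,
\end{equation*}
where $c,C>0$ depend only on $n$.
\end{lem}
\begin{proof}
We first check that any set $N\subset\R^n$ of finite positive measure
satisfies
\begin{equation}\label{eq:det}
\big|\{(l_1,\dots,l_n)\in N^n\ ;\ |\det(l_1,\dots,l_n)|\ge c|N|\}\big|
\ge c|N|^n
\end{equation}
(stronger inequalities of this type can be found in \cite{Gressman}).
Pick $l_0,\dots,l_n$ independently and uniformly in $N$. Almost surely,
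any $n$ of them are linearly independent. By symmetry, with probability
at least $\frac1{n+1}$, the number $d=|\det(l_1,\dots,l_n)|$ is the
largest in modulus among the $n+1$ determinants formed with these
vectors. In that case, Cramer's rule shows that $l_0$ belongs to
$\{\sum_{i\ge1}c_il_i\ ;\ |c_i|\le1\}$, whose volume is $2^nd$.
Conditioning on $l_1,\dots,l_n$, we get for all $\beta>0$
\begin{equation*}
\frac1{n+1}\le{\mathbb P}(d\ge\beta)+\frac{2^n\beta}{|N|}\,.
\end{equation*}
The choice $\beta=2^{-n-1}|N|/(n+1)$ proves \eqref{eq:det}.

Now let $N_h=\{l\in A\ ;\ |h\cdot Bl|\le1\}$. The points $h\in A$ such
that $|N_h|\ge\delta/2$ form a set of measure at least $\delta/2$. Apply
\eqref{eq:det} to each of these $N_h$, and integrate in $h$. Since
$|A|\le1$, Fubini's theorem provides $l_1,\dots,l_n\in A$ with
$|\det(l_1,\dots,l_n)|\ge c\delta$, and such that
\begin{equation*}
K=\{h\ ;\ |h\cdot Bl_i|\le1,\ 1\le i\le n\}
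\end{equation*}
satisfies $|A\cap K|\ge c\delta^{n+1}$. Finally,
$|K|=2^n|\det B|^{-1}|\det(l_1,\dots,l_n)|^{-1}$.
\end{proof}

We also use the Remez inequality of Brudnyi and Ganzburg \cite{BG}: if
$P$ is a real polynomial of degree at most $d$ on $\R^m$, $\Omega$ is a
convex body, and $Z\subset\Omega$ has positive measure, then
\begin{equation}\label{eq:remez}
\sup_\Omega|P|\le\left(\frac{4m|\Omega|}{|Z|}\right)^d\sup_Z|P|\,.
\end{equation}

We turn to the proposition. In the rest of this section,
$X\lessapprox Y$ means that $X\le\eps^{-C}Y$, with $C$ depending only on
the initial $Q$. Since $\eps\le\frac12$, this absorbs multiplicative
constants. Let $u=Uf$, and fix a set $E\subset\{|u|>1\}$ with
$|E|=\eps$. Its time slices $E_t$ satisfy
$|E_t|\le\|u(t)\|_{L^2}^2=1$.

\subsection*{Step 1: discarding thin slices and refocusing times}
Choose an admissible pair with $q<r$. Since
$|E_t|\le\|u(t)\|_{L^r}^r$, \eqref{eq:stri} gives
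$\int|E_t|^{q/r}dt\le C$. Therefore, if $T=\{t\ ;\ |E_t|\ge\delta\}$,
\begin{equation*}
\int_{\R^k\setminus T}|E_t|\,dt\le C\delta^{1-q/r}\,.
\end{equation*}
Fix $\delta\gtrapprox1$ so that the right hand side is at most $\eps/2$.
Note that $|T|\le1/\delta$. With $\phi_t=\1_{E_t}u(t)/|u(t)|$, we have
\begin{equation*}
\frac\eps2\le\int_T\langle u(t),\phi_t\rangle\,dt
\le\left\|\int_TU(-t)\phi_t\,dt\right\|_{L^2}.
\end{equation*}
Expanding the square of this norm, we find $s\in T$ such that
\begin{equation*}
\int_T|\langle U(t-s)\phi_s,\phi_t\rangle|\,dt\ge\frac{\eps^2\delta}4\,.
\end{equation*}
Replacing $f$ with $U(s)f$, we may assume $s=0$. Set $g=\phi_0$ and
$A=E_0$.

The integrand is at most $\min(1,\w(t)^\gamma)$. By \eqref{eq:weak} and
Lemma~\ref{lem:tail}, the three regions
\begin{equation*}
\{\w\le\alpha\}\quad;\quad\{\w\ge1/\alpha\}\quad;\quad
\{\w>\alpha,\ |t|>R\}
\end{equation*}
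contribute at most $\alpha^\gamma/\delta$, $C\alpha$ and
$C\alpha^{-1-\eta}R^{-k\eta}$, respectively. Choose
$\alpha\gtrapprox1$, then $R\lessapprox1$ with
$R\ge\max(2,\alpha^{-n/k})$, so that the sum of these three numbers is
at most $\eps^2\delta/8$. The remaining times belong to $\T_R$, so
\begin{equation}\label{eq:N}
\N(g):=\int_{\T_R}\int_{E_t}|U(t)g(x)|\,dx\,dt\gtrapprox1\,.
\end{equation}
The functional $\N$ is a seminorm. Since $|E|\le1$, H\"older's
inequality and Lemma~\ref{lem:L4} give
\begin{equation}\label{eq:NS}
\N(g\1_{A'})^4\lessapprox|{\mathcal S}(A')|\quad
\text{for all measurable }A'\subset A\,.
\end{equation}

\subsection*{Step 2: reduction to a convex set}
Let $A'\subset A$ satisfy $\N(g\1_{A'})\ge\frac12\N(g)$. By
\eqref{eq:N}, \eqref{eq:NS} and Fubini's theorem, there exist $\om$ and
$y$ such that Lemma~\ref{lem:geom} applies to $A'-y$ and
$B=Q(\om)^{-1}$, with a parameter $\gtrapprox1$. As $D$ is bounded on the
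sphere, $|\det B|\ge c$. We obtain a parallelepiped $K$ with
\begin{equation*}
|K|\le1/\beta\quad;\quad|A'\cap K|\ge\beta\,,
\end{equation*}
where $\beta\gtrapprox1$ is independent of $A'$.

Start from $A'=A$, remove $A'\cap K$, and repeat as long as the remaining
set satisfies $\N(g\1_{A'})\ge\frac12\N(g)$. Since $|A|\le1$, this stops
after at most $1/\beta$ steps. By the triangle inequality, one of the
removed sets, which we call $A_1$, satisfies
\begin{equation}\label{eq:g1}
\N(g_1)\ge\frac\beta2\,\N(g)\gtrapprox1\,,\quad\text{where }g_1=g\1_{A_1}\,.
\end{equation}
It is contained in $y_0+\rho\,G^{-T}[-1,1]^n$ for some $y_0\in\R^n$,
$|\det G|=1$ and $1\le\rho\lessapprox1$.

Perform the change of variables $x=y_0+G^{-T}x'$, and keep the same names
for $u$, $f$, $E$, $A_1$ and $g_1$. By \eqref{eq:change}, the matrices
become $Q'=Q^G$, and $U$ now stands for $U_{Q'}$. The function $D$ and
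the set $\T_R$ are unchanged, so \eqref{eq:NS} and \eqref{eq:g1} remain
valid, with $Q'$ in the definition of ${\mathcal S}$. We have gained the
inclusion $A_1\subset[-\rho,\rho]^n$.

\subsection*{Step 3: bounding the eccentricity}
We show that $\|Q'\|\lessapprox1$. By \eqref{eq:NS} and \eqref{eq:g1},
the set of $(\om,h,l)\in S^{k-1}\times[-2\rho,2\rho]^{2n}$ such that
$|h\cdot Q'(\om)^{-1}l|\le1$ has measure $\gtrapprox1$. Consider the
polynomial
\begin{equation*}
P(t,h,l)=h\cdot\big(\adj Q'(t)\big)l\,,
\end{equation*}
of degree at most $n+1$, where $\adj$ denotes the adjugate matrix. For
$(\om,h,l)$ as above and $0<s\le1$, we have
$|P(s\om,h,l)|\le D(\om)\le C$. Thus $|P|\le C$ on a subset of measure
$\gtrapprox1$ of the convex body
$\{|t|\le1\}\times[-2\rho,2\rho]^{2n}$. By \eqref{eq:remez},
\begin{equation*}
\sup_{|t|\le1}\|\adj Q'(t)\|\lessapprox1\,.
\end{equation*}
In particular, $\|Q'(\om_j)^{-1}\|\lessapprox1$ for each vector $\om_j$
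of our basis. These matrices have fixed nonzero determinants, so
$\|Q'(\om_j)\|\lessapprox1$ by Cramer's rule. By linearity in $t$,
\begin{equation}\label{eq:bounded}
\|Q'\|\lessapprox1\quad;\quad
\sup_{t\in\T_R}\left(\|Q'(t)\|+\|Q'(t)^{-1}\|\right)\lessapprox1\,.
\end{equation}

\subsection*{Step 4: concentration in a tube}
Let $\psi\in C_0^\infty(\R^n)$ be equal to $1$ on $[-1,1]^n$, and set
\begin{equation*}
m_t(y)=\psi(y/\rho)\,e^{\frac i2y\cdot Q'(t)^{-1}y}\,.
\end{equation*}
For $t\in\T_R$, \eqref{eq:bounded} and integrations by parts give
$|\widehat{m_t}(\zeta)|\lessapprox\langle\zeta\rangle^{-n-1}$. Then
\eqref{eq:kernel} yields
\begin{equation*}
|U(t)g_1(x)|\lessapprox\Phi\big(Q'(t)^{-1}x\big)\,,\quad\text{where }
\Phi=|\widehat{g_1}|*\langle\cdot\rangle^{-n-1}\,.
\end{equation*}
We have $\|\Phi\|_{L^2}\le C$, and the values of $\Phi$ on any unit cube
are comparable. For $j\in{\mathbb Z}^n$, let $I_j=j+[0,1[^n$ and
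\begin{equation*}
\nu_j=\big|\{(t,x)\in E\ ;\ t\in\T_R,\ Q'(t)^{-1}x\in I_j\}\big|\,.
\end{equation*}
Since $\sum\nu_j\le1$, \eqref{eq:g1} and the Cauchy--Schwarz inequality
imply
\begin{equation*}
1\lessapprox\sum_j\nu_j\sup_{I_j}\Phi
\le C\Big(\sum_j\nu_j^2\Big)^{1/2}\le C\sup_j\nu_j^{1/2}\,.
\end{equation*}
So $\nu_j\gtrapprox1$ for some $j$. By \eqref{eq:bounded}, the
corresponding part of $E$ lies in the tube
$\{|t|\le R_1,\ |x-Q'(t)j|\le R_1\}$, with $1\le R_1\lessapprox1$. After
a Galilean transform, we may assume $j=0$. Recalling that $|u|>1$ on
$E$, we conclude that
\begin{equation}\label{eq:tube}
\int_{|t|\le R_1}\int_{|x|\le R_1}|u(t,x)|^2\,dx\,dt\gtrapprox1\,.
\end{equation}

\subsection*{Step 5: localizing the frequency}
By Lemma~\ref{lem:smoothing} and \eqref{eq:bounded}, there is an integer
$M\lessapprox1$ such that \eqref{eq:tube} still holds when $f$ is
replaced with $f_{[-M,M]^n}$. Hence
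$\|Uf_{[-M,M]^n}\|_{L^\infty}\gtrapprox1$. Splitting $[-M,M]^n$ into unit
cubes, we find a unit cube $I$ with $\|Uf_I\|_{L^\infty}\gtrapprox1$. In
the original variables, $I$ corresponds to a translate $\tau$ of
$G[0,1]^n$. Thus $|\tau|=1$ and $\kappa(\tau)=\|Q'\|\lessapprox1$, and
Proposition~\ref{prop:main} is proved. \qed

\section{Proof of Theorems~\ref{theo:hyp} and \ref{theo:gene}}
\label{sec:theo}

By Remark~\ref{rem:examples} (i), Theorem~\ref{theo:hyp} is a particular
case of Theorem~\ref{theo:gene}. We therefore work with any $Q$
satisfying \eqref{eq:H}. Given $f\neq0$ and $\lambda>0$, define $\mu$ by
$\mu^{n/2}\|f\|_{L^2}=\lambda$, and $\widetilde f$ by
\begin{equation*}
\F\widetilde f(\xi)=\|f\|_{L^2}^{-1}\mu^{n/2}\widehat f(\mu\xi)\,.
\end{equation*}
Then $\|\widetilde f\|_{L^2}=1$,
$U(t)\widetilde f(x)=\lambda^{-1}U(t/\mu^2)f(x/\mu)$, and
\begin{equation}\label{eq:scaling}
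m:=\big|\{|U\widetilde f|>1\}\big|
=\frac{\lambda^p}{\|f\|_{L^2}^p}\,\big|\{|Uf|>\lambda\}\big|\,.
\end{equation}
By \eqref{eq:stri}, $m\le C$. If $m>0$, Proposition~\ref{prop:main}
applies to $\widetilde f$ with $\eps=\min(m,\frac12)\ge cm$.

\subsection*{The restriction estimate}
If $|\tau|=1$, then
$\|U\widetilde f_\tau\|_{L^\infty}\le\|\F\widetilde f\|_{L^\infty}$. So
with $\sigma=\min(1/C_0,2k/n)$, the proposition yields
\begin{equation*}
m\le C\eps\le C\eps^{C_0\sigma}\le C\|\F\widetilde f\|_{L^\infty}^\sigma
=C\left(\frac{\lambda\|\widehat f\,\|_{L^\infty}}{\|f\|_{L^2}^2}\right)^\sigma .
\end{equation*}
When $|\widehat f\,|\le\1_\Omega$, this and \eqref{eq:scaling} give
\begin{equation*}
\big|\{|Uf|>\lambda\}\big|\le C\lambda^{-(p-\sigma)}\|f\|_{L^2}^{p-2\sigma}
\le C\lambda^{-(p-\sigma)}|\Omega|^{\frac p2-\sigma}\,.
\end{equation*}
In other words, $\widehat f\mapsto Uf$ is of restricted weak type
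$(a_0,b_0)$, with
\begin{equation*}
b_0=p-\sigma\quad;\quad a_0=\frac{p-\sigma}{\frac p2-\sigma}\,\cdot
\end{equation*}
We check that $2<a_0\le b_0$ and $b_0=\frac p2a_0'$. The same operator
maps $L^1$ to $L^\infty$. By the Marcinkiewicz theorem in Lorentz spaces
\cite[Sect.~5.3]{BL}, it maps $L^a$ to $L^{b,a}$ for $1<a<a_0$ and
$b=\frac p2a'$. Since $a\le b$, this proves \eqref{eq:restriction}. The
case $a=2$ reads
\begin{equation}\label{eq:lorentz}
\|Uf\|_{L^{p,2}}\le C\|f\|_{L^2}\,.
\end{equation}

\subsection*{The refined estimate}
Let $\|f\|_{L^2}=1$, and denote by $X(f)$ the supremum in
\eqref{eq:refined}. It is invariant under dilations, so
Proposition~\ref{prop:main} gives $X(f)\ge\eps^{2C_0}\ge cm^{2C_0}$ for
every $\lambda$. In view of \eqref{eq:scaling},
\begin{equation*}
\|Uf\|_{L^{p,\infty}}\le CX(f)^{1/(2pC_0)}\,.
\end{equation*}
Then \eqref{eq:refined} follows from \eqref{eq:lorentz} and the
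inequality
$\|u\|_{L^p}\le C\|u\|_{L^{p,2}}^{2/p}\|u\|_{L^{p,\infty}}^{1-2/p}$.

\subsection*{Extremizers}
Fix an admissible pair. In this paragraph, $\|\cdot\|$ denotes the norm
of $L^q(\R^k;L^r(\R^n))$, and $S$ is the best constant in
\eqref{eq:stri}. Let $\|f_j\|_{L^2}=1$ and $\|Uf_j\|\to S$.

If $(q,r)\ne(p,p)$, then $(q,r)$ lies strictly between $(p,p)$ and
another admissible pair. By H\"older's inequality and \eqref{eq:stri},
we have in all cases $\|Uf_j\|_{L^p}\ge c>0$ for large $j$. Apply
\eqref{eq:refined}. Note that
$\|Uf_\tau\|_{L^\infty}\le|\tau|^{1/2}\|f\|_{L^2}$, and that $\kappa$ is
bounded from below, since $D(\om_1)\ne0$. We obtain parallelepipeds
$\tau_j$ and points $(t_j,x_j)$ such that
\begin{equation*}
\kappa(\tau_j)\le C\quad;\quad
\big|U(t_j)(f_j)_{\tau_j}(x_j)\big|\ge c\,|\tau_j|^{1/2}\,.
\end{equation*}
Using the symmetries, we may assume that $(t_j,x_j)=0$ and
$\tau_j=G_j[0,1]^n$, with $|\det G_j|=1$. Let $h_j=f_j^{G_j}$ and
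$U_j=U_{Q^{G_j}}$. By \eqref{eq:change}, $U_j$ has norm $S$, and
$\|U_jh_j\|\to S$. The sequence $Q^{G_j}$ is bounded, and
$|\int_{[0,1]^n}\widehat{h_j}|\ge c$. Up to a subsequence,
\begin{equation*}
Q^{G_j}\to Q'\in\overline\O\quad;\quad
h_j\rightharpoonup h\neq0\ \text{ weakly in }L^2\,.
\end{equation*}
Let $U'=U_{Q'}$.

We claim that $U_jh\to U'h$ in $L^qL^r$. By the uniformity of
\eqref{eq:stri} on $\overline\O$, it suffices to prove this when $h$ is
a Schwartz function. In that case, $U_j(t)h\to U'(t)h$ in $L^r$ for each
$t$, by the Hausdorff--Young inequality. Together with \eqref{eq:dispr},
the same inequality gives $\|U_j(t)h\|_{L^r}^q\le C\min(1,\w(t)^2)$.
This function is integrable by \eqref{eq:H}, and the claim follows by
dominated convergence. The argument applies to any $h\in L^2$, so $U'$
has norm at most $S$.

Next, let $v_j=U_j(h_j-h)$. By weak convergence, the contribution of the
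frequencies $|\xi|\le M$ to $v_j$ is bounded and tends to zero
pointwise. By Lemma~\ref{lem:smoothing}, the contribution of the other
frequencies is $O(M^{-1/2})$ in $L^2_{\rm loc}$, uniformly in $j$. Thus
$v_j\to0$ in $L^2_{\rm loc}$, and we may assume that $v_j\to0$ almost
everywhere.

With $\alpha=\min(q,r)>2$, we now have the Brezis--Lieb type inequality
(compare \cite{FS})
\begin{equation}\label{eq:BL}
\limsup\|U'h+v_j\|^\alpha\le\|U'h\|^\alpha+\limsup\|v_j\|^\alpha\,.
\end{equation}
Indeed, by Egorov's theorem and dominated convergence, there is a bounded
set $Z$ on which $v_j\to0$ uniformly, and such that $\|\1_{Z^c}U'h\|$ is
as small as we wish. Up to a small error, $U'h+v_j$ is then equal to
$\1_ZU'h+\1_{Z^c}v_j$. For functions $u,v$ with disjoint supports, the
triangle inequality in $L^{q/\alpha}L^{r/\alpha}$ gives
$\|u+v\|^\alpha\le\|u\|^\alpha+\|v\|^\alpha$, and \eqref{eq:BL} follows.

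Since $\|U'h+v_j\|\to S$ and
$\|h_j-h\|_{L^2}^2\to1-\|h\|_{L^2}^2$, we infer
\begin{equation*}
1\le\|h\|_{L^2}^\alpha+\left(1-\|h\|_{L^2}^2\right)^{\alpha/2}.
\end{equation*}
As $\alpha>2$ and $h\ne0$, this forces $\|h\|_{L^2}=1$. Therefore
$h_j\to h$ strongly, and $\|U'h\|=S$. This proves the last assertion of
Theorem~\ref{theo:gene}.

Suppose finally that $\O$ is closed. Then $Q'=Q^G$ for some $G$. A closed
orbit of a Lie group is homeomorphic to the quotient of the group by the
stabilizer, so we can write $G_j=O_jG_j'$, with $Q^{O_j}=Q$ and
$G_j'\to G$. Since $h_j=(f_j^{O_j})^{G_j'}$, the sequence $f_j^{O_j}$
converges in $L^2$, and its limit is an extremizer for $Q$. \qed

\section{Discussion}
\label{sec:discussion}

The exponents $\theta$ and $a_0-2$ which come out of the proof are small,
and we have not tried to optimize them. For hyperbolic paraboloids, the
restriction conjecture predicts \eqref{eq:restriction} whenever
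$b>2+\frac2n$. Theorem~\ref{theo:hyp} shows that the scale invariant
range goes past $b=2+\frac4n$ in every dimension, but it remains far from
the conjectured one. For $n=2$, it does not improve on \cite{Stovall}.

We do not identify the extremizers. By \cite{COS}, in the indefinite case
with $k=1$ and $q=r$, they are not Gaussian. When $\O$ is not closed, a
maximizing sequence might converge only to an extremizer of a degenerate
surface $Q'\in\overline\O\setminus\O$. We do not know whether this
happens.

Assumption \eqref{eq:H} is not necessary for the Stein--Tomas inequality.
For the product of two parabolas, $Q(t)=\operatorname{diag}(t_1,t_2)$,
that inequality follows from the one dimensional one, whereas
$\w(t)=|t_1t_2|^{-1}$ is not in $L^1_w(\R^2)$. There the two time
variables can be rescaled independently, and Step~1 does not apply.

In the other direction, a weak $L^1$ rate does not by itself imply
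\eqref{eq:restriction} for some $a>2$. Bourgain \cite{Bo91} showed that
no gain over the Stein--Tomas exponent is possible for the phase
$x\cdot\xi+t\xi_1\xi_2+\frac12t^2\xi_1^2$, although it has the same
dispersive rate as the free equation in the plane. In our argument, the
linearity of $t\mapsto Q(t)$ enters through Lemma~\ref{lem:L4}:
averaging along rays in $t$ controls $Q(t)^{-1}$ itself, and not only its
derivative. This is what removes the quadratic oscillation in Step~4.

\end{document}
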